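\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}
\newtheorem{propo}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{corol}[teo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}

\title{Conservative birational twist maps\\ are either integrable or chaotic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a birational map of the real plane that acts on some annulus as an area preserving twist map. We prove that every invariant circle of the annulus with rational rotation number lies on an algebraic curve. It follows that the usual notions of integrability coincide for $F$: having a rational first integral, having a meromorphic Lie symmetry on the annulus, having zero algebraic entropy, and having zero topological entropy on the annulus. In particular, if $F$ has no rational first integral, there are horseshoes in every neighbourhood of every elliptic point with twist. As applications we determine the rational recurrences $x_{k+2}+x_k=f(x_{k+1})$ that can have a non-chaotic twist annulus, and we prove that the conservative Gumowski--Mira map and a family of Lyness-type maps are chaotic.
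\end{abstract}

\noindent{\sl 2020 Mathematics Subject Classification:} 37E40, 37J30, 37J70, 37F80, 39A36.

\noindent{\sl Keywords:} Birational maps, Lie symmetries, twist maps, invariant circles, algebraic entropy, difference equations.

\section{Introduction}

The Lyness map $(x,y)\mapsto(y,(a+y)/x)$ rotates the ovals of a pencil of cubics \cite{Z}. Beukers and Cushman \cite{BC} proved Zeeman's conjecture on its rotation number with the help of a differential equation whose orbits are these ovals. Cima, Gasull and Ma\~nosa \cite{CGM1} made this into a general method. In the plane, a first integral and an invariant area produce a vector field that commutes with the map, and the flow of this field describes the dynamics.

The method needs a first integral as its input. One would like to know which maps it can reach, and what the other maps do. For birational maps, numerical experiments going back to Gumowski and Mira \cite{GM} suggest that there is no middle ground: either there is a rational first integral or the real dynamics is chaotic. The algebraic entropy of Bellon and Viallet \cite{BV} is widely used to decide between the two cases. However, it is an invariant of the complex map, and it only bounds the real topological entropy from above. In this paper we prove the alternative, and justify the test, under a twist hypothesis.

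We need some definitions. Throughout, $F$ is a birational map of $\R^2$, and $d$ is its degree as a map of the projective plane. Its {\it algebraic entropy} is $\lim\frac1n\log\deg F^n$. A {\it first integral} is a non-constant function $V$ with $V\circ F=V$. A {\it Lie symmetry} is a vector field $X\not\equiv0$ with $X\circ F=DF\cdot X$; this is condition $X$ of \cite{CGM1}.

We call a compact set $A\subset\R^2$ a {\it twist annulus} of $F$ when:
\begin{itemize}
\item $F$ is regular near $A$, $F(A)=A$, and there is a positive analytic function $\mu$ near $A$ such that $\mu\circ F=\det(DF)\,\mu$. This is condition $\mu$ of \cite{CGM1}, and it says that $F$ preserves the area $dx\,dy/\mu$.
\item There are smooth coordinates $(\theta,r):A\to\R/\Z\times[0,1]$ with $\partial(\theta\circ F)/\partial r>0$, and $F$ preserves each boundary circle. The rotation numbers of these two circles, for a fixed lift, are $\rho_0<\rho_1$.
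\end{itemize}
An {\it invariant circle} is a homotopically non-trivial simple closed curve $C\subset A$ with $F(C)=C$. No smoothness is assumed. A function is {\it meromorphic on $A$} if it is a quotient of two real analytic functions on a connected neighbourhood of $A$.

The basic result is the following.

\begin{teo}\label{main1}
Let $A$ be a twist annulus of a birational map $F$. Then every invariant circle in $A$ with rational rotation number is contained in an algebraic curve.
\end{teo}

From it we obtain our main theorem.

\begin{teo}\label{main2}
Let $A$ be a twist annulus of a birational map $F$ of degree $d$. The following statements are equivalent:
\begin{itemize}
\item[(a)] $F$ has a rational first integral.
\item[(b)] The algebraic entropy of $F$ is zero.
\item[(c)] The topological entropy of $F|_A$ is zero.
\item[(d)] Every number in $[\rho_0,\rho_1]$ is the rotation number of an invariant circle.
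\item[(e)] There are more than $3d$ invariant circles whose rotation numbers are rational and have pairwise different denominators, in lowest terms.
\item[(f)] $F$ has a first integral that is meromorphic on $A$.
\item[(g)] $F$ has a Lie symmetry that is meromorphic on $A$.
\end{itemize}
\end{teo}

Statements (c)--(g) concern a real annulus, which may be very small, while (a) and (b) are global and algebraic. Statement (d) holds whenever $A$ is continuously foliated by invariant circles. So (d)$\Rightarrow$(a) is the analogue, for birational maps, of Birkhoff's conjecture on integrable billiards, and (e) shows that finitely many circles suffice. The equivalence of (c) and (g) says that the method of \cite{CGM1} applies to every birational twist map that is not chaotic.

Twist annuli are abundant. Let $p$ be a fixed point near which $F$ is regular and preserves an analytic area, with multipliers $e^{\pm i\omega}$, $\omega\in\R$. We call $p$ a {\it twist point} if, for some $s\ge1$, we have $e^{ij\omega}\ne1$ for $1\le j\le 2s+2$, and one of the first $s$ Birkhoff constants is not zero. When $\omega/2\pi$ is irrational, this just means that $F$ is not formally linearizable at $p$.

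\begin{corol}\label{coro1}
Let $p$ be a twist point of a birational map $F$ that has no rational first integral. Then every neighbourhood of $p$ contains a horseshoe. Moreover, $F$ has no meromorphic first integral and no meromorphic Lie symmetry in any neighbourhood of $p$.
\end{corol}

The hypothesis on $F$ holds whenever its algebraic entropy is positive. For second order difference equations it can be read from the formula. The degree of a rational function of one variable means its degree as a map of $\PP^1$.

\begin{corol}\label{coro2}
Let $f$ be a real rational function.
\begin{itemize}
\item[(i)] If $F(x,y)=(y,-x+f(y))$ has a twist annulus with zero topological entropy, then
\begin{equation}\label{mcm}
f(x)=-\frac{a_1x^2+a_3x+a_4}{a_0x^2+a_1x+a_2}\qquad\text{or}\qquad f(x)=x+a_0+\frac{a_1}{x-a_0}
\end{equation}
for some real constants $a_j$. Conversely, for these $f$ the map $F$ has a rational first integral.
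\item[(ii)] If $F(x,y)=(y,f(y)/x)$ has a twist annulus with zero topological entropy, then $\deg f\le2$.
\end{itemize}
\end{corol}

The first family in (\ref{mcm}) is McMillan's \cite{Mc}. Suris \cite{S} classified the recurrences $x_{k+2}+x_k=f(x_{k+1})$ having a first integral of a prescribed form. Corollary \ref{coro2} assumes that $f$ is rational, but does not assume any first integral.

Let us describe the closest earlier work. Zehnder \cite{Ze} proved that homoclinic points accumulate on an elliptic point for {\it generic} area preserving maps, but this does not decide the question for a given map. Cima, Gasull and Ma\~nosa \cite{CGM2} proved local non-integrability for several measure preserving maps by showing that integrability near a twist point forces continua of periodic points. That argument does not give chaos. Ushiki \cite{U} showed that a biholomorphic map of $\C^2$ has no saddle connections, and this applies to polynomial automorphisms such as H\'enon maps. Birational maps do have connections, and their periodic points may be degenerate. We use Ushiki's idea of uniformizing the complexified connection to show that every connection on an invariant circle is algebraic, also when its endpoints are degenerate. The passage from many invariant curves to a first integral is an argument of Darboux type, known in great generality from work of Cantat and of Bell, Rogalski and Sierra; see \cite{BMT}. The algebraic part of Corollary \ref{coro2} is an elementary version of the pole counting in \cite{AHH,HK}.

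The twist hypothesis is essential to our proofs. In particular, we do not decide whether a birational map with positive algebraic entropy can be conjugate to an irrational rotation near a real fixed point, and we do not treat maps that are only analytic.

Section \ref{prel} contains the tools. Section \ref{proofs} proves the four results above, and Section \ref{exem} applies them to two families of difference equations.

\section{Preliminary results}\label{prel}

We use the following known theorems. In (K1)--(K3), $A$ is a twist annulus. A change of coordinates of the form $(\tilde\theta(\theta),\tilde r(\theta,r))$ makes the invariant area standard and keeps the twist condition, so the usual statements apply.

\begin{itemize}
\item[(K1)] (Birkhoff; see \cite[Ch.~I]{He}.) Every invariant circle is the graph of a Lipschitz function $r=r(\theta)$.
\item[(K2)] (Angenent \cite{A}; see also \cite{Bo}.) If $F|_A$ has zero topological entropy, then every number in $(\rho_0,\rho_1)$ is the rotation number of an invariant circle.
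\item[(K3)] (Katok \cite{K}.) If $F|_A$ has positive topological entropy, then $A$ contains a horseshoe, that is, a hyperbolic set on which an iterate of $F$ is conjugate to a full shift on two symbols.
\item[(K4)] A planar birational map with a rational first integral has zero algebraic entropy \cite{DF,DN}. The topological entropy on a compact invariant set where the map and its inverse are regular is at most the algebraic entropy \cite{DS}.
\item[(K5)] (Moser; see \cite[\S\S32--34]{SM}.) Near a twist point there are analytic coordinates whose polar form $(\theta,r)$ gives $\theta\circ F=\theta+\omega+br^{2s}+O(r^{2s+1})$, with $b\ne0$ and $s\ge1$. Every neighbourhood of the point contains two smooth invariant graphs $r=r(\theta)$ with different rotation numbers.
\end{itemize}

Let $C$ be an invariant circle whose rotation number is rational with denominator $q$, and put $G=F^q$. Since $F$ preserves the orientation of $C$, the map $G$ has fixed points on $C$, and all of them have minimal period $q$ under $F$. Our first lemma restricts their linear part. We write $e=\partial/\partial r$.

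\begin{lem}\label{linear}
Let $p\in C$ be a fixed point of $G$. Then $d\theta(DG(p)e)>0$. Moreover, either $p$ is a saddle with positive multipliers, or $DG(p)$ is unipotent and different from the identity.
\end{lem}

\begin{proof}
By (K1), the slopes of the secants of $C$ from $p$ to nearby points on its right have a non-empty compact set of limit values. The map $DG(p)$ permutes the corresponding rays, and it preserves their order because $\det DG(p)=1$. So it fixes the ray of largest slope. Thus $DG(p)$ has a positive eigenvalue, and it is either hyperbolic or unipotent.

Let $v$ span that ray. The vectors $v_n=DF^n(p)v$ are limits of secant directions of $C$, so $d\theta(v_n)>0$. Write $DF^n(p)e=\alpha_nv_n+\beta_ne$. Then $\alpha_0=0$, and $\beta_n>0$ because $F$ preserves orientation. Applying $DF$ and then $d\theta$ we get
$$\alpha_{n+1}=\alpha_n+\beta_n\,\frac{d\theta(DF\,e)}{d\theta(v_{n+1})}>\alpha_n .$$
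Hence $\alpha_q>0$, which gives the remaining assertions.
\end{proof}

A {\it connection} is a component $\gamma$ of $C\setminus{\rm Fix}(G)$. All its points move monotonically under $G$ from one endpoint $p_-$ to the other endpoint $p_+$. The two endpoints may coincide. The next result complexifies $\gamma$ near an endpoint. Invariant curves at degenerate fixed points are constructed in \cite{Fo,Ha}. We give a full proof because we need a sector of opening larger than $\pi$, and we need to know that the curve contains $\gamma$.

\begin{propo}\label{local}
Let $\gamma$ be a connection. Then $p=p_+$ is an isolated fixed point of $G$. There are a domain $\Omega\subset\C$, an affine map $T$ and a holomorphic map $\sigma:\Omega\to\C^2$, with $\sigma\circ T=G\circ\sigma$, of one of the following types:
\begin{itemize}
\item[(H)] $\Omega$ is a disc centred at $0$, $T(z)=\lambda z$ with $0<\lambda<1$, and $\sigma(0)=p$.
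\item[(P)] $\Omega=\{|\arg(z-R_0)|<5\pi/8\}$, $T(z)=z+1$, and $\sigma(z)\to p$ as $z\to\infty$ in $\Omega$.
\end{itemize}
Every forward orbit in $\gamma$ enters $\sigma(\Omega)$. If $z\ne z'$, then $\sigma(T^nz)\ne\sigma(T^nz')$ for all large $n$. The same statements hold for $G^{-1}$ at $p_-$.
\end{propo}

\begin{proof}
If $p$ is a saddle, the linearizing parametrization of its complex local stable manifold gives (H). By Lemma \ref{linear} we may therefore assume that $DG(p)$ is unipotent. The argument for $G^{-1}$ is identical.

\smallskip
{\it Step 1: coordinates.} Let $x$ be the affine function with $x(p)=0$ and $dx=\pm d\theta(p)$. By (K1) it is strictly monotone on $C$ near $p$. We choose the sign so that $x>0$ on the end of $\gamma$ that tends to $p$. Put $y=x\circ G-x$. By Lemma \ref{linear}, $(x,y)$ are analytic coordinates near $p$. Since $(DG(p)-I)^2=0$,
$$G(x,y)=(x+y,\;y+\varphi(x,y)),$$
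where $\varphi$ vanishes to second order at the origin.

Let $g(x)=\varphi(x,0)$. We have $\det DG=1+\varphi_y-\varphi_x$ and $G(x,0)=(x,g(x))$. As $G$ preserves an analytic area, $\det DG(x,0)=1+O(g(x))$. Hence $\varphi_y(x,0)=g'(x)+O(g(x))$. If $g\equiv0$, then $\varphi=O(y^2)$. Otherwise $g(x)=ax^m+\cdots$, with $a\ne0$ and $m\ge2$, and
\begin{equation}\label{phi}
\varphi(x,y)=ax^m+O(x^{m+1})+y\,O(x^{m-1})+O(y^2).
\end{equation}

\smallskip
{\it Step 2: the real orbits.} Let $(x_n,y_n)$ be an orbit in $\gamma$ close to $p$. Then $x_n$ decreases to $0$, so $s_n=y_n/x_n\in(-1,0)$ and $\sum|y_n|<\infty$. Also $s_{n+1}(1+s_n)=s_n+o(1)$. For $s=\liminf s_n$ this gives $s\ge s(1+s)$, so $s=0$. Thus $y_n=o(x_n)$.

If $g\equiv0$, then $y_{n+1}=(1+O(y_n))y_n$, and $y_n$ tends to a non-zero limit. This is absurd. So $g\not\equiv0$ and $p$ is an isolated fixed point. By (\ref{phi}),
$$y_{n+1}=(1+O(y_n))\,y_n+ax_n^m(1+o(1)).$$
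The product of the factors $1+O(y_n)$ converges, and $y_n\to0$. Therefore $y_n\sim-aZ_n$, where $Z_n=\sum_{j\ge n}x_j^m$. In particular $a>0$. Since $x_{n+1}/x_n\to1$, we have $x_n^m=o(Z_n)$, and so
$$Z_n^2-Z_{n+1}^2\sim2Z_nx_n^m\sim\frac2a\,x_n^m|y_n|\sim\frac{2\,(x_n^{m+1}-x_{n+1}^{m+1})}{a(m+1)}.$$
Summing these relations we conclude that
\begin{equation}\label{w0}
\frac{y_n}{x_n^{(m+1)/2}}\longrightarrow w_0:=-\sqrt{\frac{2a}{m+1}} .
\end{equation}

\smallskip
{\it Step 3: blow-up.} Put $k=m-1$, $x=t^2$, $y=t^{m+1}w$ and $u=w-w_0$. A tilde will denote the image under $G$. By (\ref{phi}), the map is holomorphic near $(t,u)=(0,0)$, and
$$\tilde t=t(1+t^kw)^{1/2},\qquad \tilde w=w+t^k\Big(a-\frac{m+1}2w^2\Big)+O(t^{k+1}).$$
Set $\zeta=ct^{-k}$, with $c=-2/(kw_0)>0$, and $\kappa=2(m+1)/k$. We use principal branches for the powers of $\zeta$, and we regard $t=(c/\zeta)^{1/k}$ as a function of $\zeta$. Then
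\begin{align}
\tilde\zeta&=\zeta(1+t^kw)^{-k/2}=\zeta+1+\frac u{w_0}+O(\zeta^{-1}),\label{zeta}\\
\tilde u&=\Big(1+\frac\kappa\zeta\Big)u+\frac{E_0(t,u)}\zeta,\label{u}\\
\tilde u\,\tilde\zeta^{-\kappa}&=u\,\zeta^{-\kappa}+\zeta^{-\kappa-1}E(t,u).\label{v}
\end{align}
Here $E_0$ and $E$ are holomorphic near the origin and are $O(|t|+|u|^2)$. Equation (\ref{v}) follows from (\ref{u}) and from $(\zeta/\tilde\zeta)^\kappa=(1+t^kw)^{m+1}$.

\smallskip
{\it Step 4: an invariant graph.} Let $\Sigma=\{|\arg(\zeta-R)|<3\pi/4\}$. Let $\mathcal K$ be the set of holomorphic functions $U$ on $\Sigma$ with $|U(\zeta)|\le M|\zeta|^{-1/k}$. It is convex, and compact for locally uniform convergence. We will fix $M$ first and then take $R$ large.

For $U\in\mathcal K$ let $h_U(\zeta)=\tilde\zeta(\zeta,U(\zeta))$. By (\ref{zeta}), $|h_U(\zeta)-\zeta-1|\le1/10$. Hence $h_U(\Sigma)\subset\Sigma$, and the iterates $\zeta_n=h_U^n(\zeta)$ satisfy
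\begin{equation}\label{escape}
|\zeta_n|\ge c_0(|\zeta|+n)
\end{equation}
for an absolute constant $c_0>0$. Define
$$(\mathcal TU)(\zeta)=-\zeta^\kappa\sum_{n\ge0}\zeta_n^{-\kappa-1}E\big(t(\zeta_n),U(\zeta_n)\big).$$
For $R$ large, the factor $E$ is bounded by $K|\zeta_n|^{-1/k}$, with $K$ independent of $M$. By (\ref{escape}), $|\mathcal TU(\zeta)|\le K'|\zeta|^{-1/k}$, with $K'$ independent of $M$. Take $M=K'$. Then $\mathcal T$ maps $\mathcal K$ into itself, and it is continuous by dominated convergence. The Schauder--Tychonoff theorem gives a fixed point $U$. By (\ref{v}), the graph $u=U(\zeta)$ is mapped into itself. Write $h=h_U$.

\smallskip
{\it Step 5: the real orbits lie on the graph.} By (\ref{w0}), an orbit in $\gamma$ has coordinates $(\zeta_n,u_n)$ with $\zeta_n\to+\infty$ and $u_n\to0$. Put
$$\delta_n=u_n-U(\zeta_n),\qquad \psi_n(u)=\tilde u(\zeta_n,u)-U(\tilde\zeta(\zeta_n,u)).$$
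Then $\psi_n(u_n)=\delta_{n+1}$ and $\psi_n(U(\zeta_n))=0$. Cauchy's estimate gives $U'=o(1/\zeta_n)$ near $\zeta_n$. So, by (\ref{zeta}) and (\ref{u}), $\psi_n'=1+(\kappa+o(1))/\zeta_n$ on the segment joining $u_n$ and $U(\zeta_n)$. Thus $|\delta_{n+1}|\ge|\delta_n|$ for large $n$. Since $\delta_n\to0$, it vanishes for large $n$.

\smallskip
{\it Step 6: the parameter.} We have $h(\zeta)=\zeta+1+O(|\zeta|^{-1/k})$. Consider the smaller sector $\Sigma'=\{|\arg(\zeta-R')|<2\pi/3\}$, with $R'$ large. It is mapped into itself by $h$, and on it $h'=1+O(|\zeta|^{-1-1/k})$. By (\ref{escape}), the derivatives $(h^n)'$ converge uniformly on $\Sigma'$. So, for a fixed $\zeta_*\in\Sigma'$, the functions $h^n-h^n(\zeta_*)$ converge to a holomorphic function $\Phi$ with
$$\Phi\circ h=\Phi+1,\qquad\Phi'(\zeta)=1+O(|\zeta|^{-1/k}).$$
Any two points of $\Sigma'$ are joined in $\Sigma'$ by a path of length at most twice their distance. Hence $\Phi$ is injective when $R'$ is large. Also $\Phi(\zeta)=\zeta+o(|\zeta|)$. By Rouch\'e's theorem, $\Phi(\Sigma')$ contains a sector $\Omega$ as in (P), and $\Phi^{-1}(z)\sim z$ on it.

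Let $\sigma(z)$ be the point with $\zeta=\Phi^{-1}(z)$ and $u=U(\zeta)$. It satisfies (P), and by Step 5 every orbit in $\gamma$ enters $\sigma(\Omega)$. Finally, $\arg\Phi^{-1}(z+n)\to0$, and $x=(c/\zeta)^{2/k}$ is injective on a narrow sector around the positive axis. This proves the last assertion.
\end{proof}

We can now prove the central step. It is the only place where a transcendental object is shown to be algebraic.

\begin{propo}\label{global}
Every connection $\gamma$ is contained in an irreducible algebraic curve $\Gamma\subset\PP^2(\C)$ with $G(\Gamma)=\Gamma$.
\end{propo}

\begin{proof}
Let $(\sigma_+,T_+)$ and $(\sigma_-,T_-)$ be given by Proposition \ref{local} for $G$ and for $G^{-1}$. Suppose that the image of one of the maps $\sigma_\pm$ lies in an algebraic curve. Its Zariski closure $\Gamma$ is then irreducible and invariant. It contains an iterate of each point of $\gamma$, and $G$ is a local biholomorphism along $\gamma$. So $\gamma\subset\Gamma$ and we are done. We assume that neither image lies in an algebraic curve, and we derive a contradiction.

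The formulas $\sigma_\pm=G^{\mp n}\circ\sigma_\pm\circ T_\pm^n$ extend $\sigma_\pm$ to holomorphic maps $\C\to\PP^2(\C)$. Indeed, a rational map composed with a holomorphic curve extends holomorphically across the points of indeterminacy. Both images contain $\gamma$. Hence the analytic set $\{(z,z'):\sigma_+(z)=\sigma_-(z')\}$ is uncountable. It therefore has a component of dimension one, and the two images have a germ of curve in common.

Consider the set of all germs of irreducible analytic curves in $\PP^2(\C)$. With the normalizations of their representatives as charts, it is a disjoint union of Riemann surfaces; it is Hausdorff by the identity principle. The map $\pi$ that sends a germ to its base point is holomorphic, and every non-constant holomorphic curve in $\PP^2(\C)$ lifts through $\pi$. Let $S$ be the component containing the common germ. We obtain holomorphic lifts
$$\hat\sigma_\pm:\C\to S,\qquad\pi\circ\hat\sigma_\pm=\sigma_\pm .$$

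By analytic continuation, no germ in $S$ lies in an algebraic curve. This has two consequences. First, $S$ is not compact, by the theorems of Remmert and Chow. Second, neither $G$ nor $G^{-1}$ contracts a germ in $S$. So $G$ induces an automorphism $\hat G$ of $S$, and
$$\hat G^{\pm1}\circ\hat\sigma_\pm=\hat\sigma_\pm\circ T_\pm .$$
If $\hat\sigma_\pm(z)=\hat\sigma_\pm(z')$, this relation gives $\sigma_\pm(T_\pm^nz)=\sigma_\pm(T_\pm^nz')$ for all $n$. By Proposition \ref{local}, $z=z'$. Thus both lifts are injective.

Since $S$ is not compact and receives a non-constant map from $\C$, its universal cover is $\C$. The lift of $\hat\sigma_\pm$ to this cover is an injective entire function, so it is affine. It follows that the covering is trivial and that $\hat\sigma_\pm$ are biholomorphisms onto $S$. Hence $L=\hat\sigma_+^{-1}\circ\hat\sigma_-$ is affine, and it conjugates $T_-^{-1}$ to $T_+$.

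The derivative of $T_+$ lies in $(0,1]$, and that of $T_-^{-1}$ lies in $[1,\infty)$. So both equal $1$. Thus both endpoints are of type (P), and $L(z)=b-z$ for some $b$. This means that $\sigma_+(z)=\sigma_-(b-z)$. Therefore $\sigma_+$ tends to $p_+$ in a sector of opening $5\pi/4$ around the positive axis, and to $p_-$ in a sector of the same opening around the negative axis. These two sectors cover a neighbourhood of infinity. So $\sigma_+$ is bounded there, and it extends holomorphically to $\PP^1(\C)$. Its image is then an algebraic curve, which is the desired contradiction.
\end{proof}

A {\it cycle of curves} is a finite set of irreducible curves in $\PP^2(\C)$, none of them contracted, that $F$ permutes cyclically. The next lemma is an effective planar case of the results discussed in \cite{BMT}.

\begin{lem}\label{darboux}
If $F$ has more than $3d$ cycles of curves, then it has a rational first integral.
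\end{lem}

\begin{proof}
Write $F$ in homogeneous coordinates. The curves that it contracts are the components $J_1=0,\dots,J_\ell=0$ of its Jacobian curve, so $\ell\le3d-3$. Let $P=0$ be the reduced equation of a cycle. Its pull-back consists of the cycle itself, with multiplicity one, and of contracted curves. Thus
$$P\circ F=c\,P\,J_1^{n_1}\cdots J_\ell^{n_\ell},\qquad c\in\C^*.$$
Associate to the cycle the vector $(\deg P,n_1,\dots,n_\ell)\in\Z^{\ell+1}$. We have at least $\ell+4$ such vectors, so they satisfy three independent integer relations. The corresponding products of powers of the polynomials $P$ are rational functions $R_1,R_2,R_3$ with $R_i\circ F=c_iR_i$. They are multiplicatively independent modulo constants, because different cycles have no common component.

Three rational functions on the plane are algebraically dependent. Take a linear relation among monomials in $R_1,R_2,R_3$ with the least number of terms. Composing with $F$ multiplies each monomial by a constant, and by minimality these constants are all equal. The quotient of two monomials of the relation is then non-constant and invariant. Since $F$ is real, the real part or the imaginary part of this quotient is a real rational first integral.
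\end{proof}

\section{Proof of the main results}\label{proofs}

\noindent{\bf Proof of Theorem \ref{main1}.} Let $C$, $q$ and $G=F^q$ be as in Section \ref{prel}. By Lemma \ref{linear}, $G$ is not the identity. So its fixed points lie in an algebraic curve, and only finitely many of them are isolated. By Proposition \ref{local}, the endpoints of every connection are isolated fixed points. Hence $C$ contains finitely many connections. Each of them lies in an algebraic curve by Proposition \ref{global}. \qed

\bigskip

\noindent{\bf Proof of Theorem \ref{main2}.} The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are (K4), and (c)$\Rightarrow$(d) is (K2). The implications (d)$\Rightarrow$(e) and (a)$\Rightarrow$(f) are clear.

\smallskip
(e)$\Rightarrow$(a). To each invariant circle $C$ whose rotation number has denominator $q$ we attach a cycle of curves that determines $q$. Lemma \ref{darboux} then gives (a). The curves below meet $A$, where all the iterates of $F$ are local biholomorphisms, so no iterate contracts them.

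Suppose first that $G=F^q$ is the identity on $C$. Take an irreducible curve $\Gamma$ of fixed points of $G$ that contains infinitely many points of $C$. These points have minimal period $q$. So $F$ has order exactly $q$ on the cycle of $\Gamma$.

Otherwise $C$ contains a connection $\gamma$, and we take the curve $\Gamma$ of Proposition \ref{global}. Then $F$ has infinite order on the cycle of $\Gamma$. We claim that the length $j$ of this cycle is $q$. Clearly $j$ divides $q$. Choose $z\in\gamma$ such that $z$ and $F^j(z)$ are smooth points of $\Gamma$. The map $G$ induces an automorphism of the normalization of $\Gamma$. The forward orbit of $z$ is infinite and accumulates only on the finite set lying over $p_+$. Automorphisms of infinite order of elliptic curves have no such orbits, and curves of higher genus have finite automorphism groups. So the normalization is $\PP^1$, and the automorphism is loxodromic or parabolic. All its non-fixed points have the same forward limit. Hence $G^n(F^j(z))\to p_+$. This sequence also tends to $F^j(p_+)$, so $F^j(p_+)=p_+$. Therefore $q$ divides $j$, which proves the claim.

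In summary, $q$ is the order of $F$ on the cycle if this order is finite, and the length of the cycle otherwise.

\smallskip
(f)$\Rightarrow$(g). If $V$ is a first integral, then $X=\mu\,(-V_y,V_x)$ is a Lie symmetry \cite{CGM1}. It is meromorphic when $V$ is.

\smallskip
(g)$\Rightarrow$(c). Write $X=X_0/\phi$, with $X_0$ and $\phi$ analytic. Let $p$ be a saddle of period $n$ with $\phi(p)\ne0$. Then $X(p)=DF^n(p)X(p)$, and so $X(p)=0$. Thus the non-zero analytic function $\phi\,|X_0|^2$ vanishes at all periodic saddles. If (c) fails, then by (K3) this function vanishes on a horseshoe $\Lambda$, since periodic saddles are dense in $\Lambda$. Its zero set is a smooth curve near all but finitely many points of $\Lambda$. But each point of $\Lambda$ is accumulated by $\Lambda$ along both its stable and its unstable manifold, and these are transversal. This is a contradiction. \qed

\bigskip

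\noindent{\bf Proof of Corollary \ref{coro1}.} In the coordinates of (K5), the derivative $\partial(\theta\circ F)/\partial r=2sb\,r^{2s-1}+O(r^{2s})$ has constant sign for small $r>0$. Reversing $\theta$ if necessary, we may assume that it is positive. Take two invariant graphs as in (K5), and rescale $r$ affinely on each ray between them. We obtain a twist annulus inside any given neighbourhood of $p$. As (a) of Theorem \ref{main2} fails, so do (c), (f) and (g). The horseshoe is given by (K3). \qed

\bigskip

\noindent{\bf Proof of Corollary \ref{coro2}.} In both cases Theorem \ref{main2} gives a rational first integral $V$. It cannot depend on $x$ alone, because $V\circ F$ would then depend on $y$ alone. So only finitely many level curves of $V$ contain a vertical line, or a curve contracted by $F$ or $F^{-1}$. Take any other level curve. Its irreducible components are permuted by $F$. Let $\Gamma$ be the normalization of one of them. The functions $x_n=x\circ F^n$ are non-constant on $\Gamma$, and their degrees $d_n$ form a periodic sequence.

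The function $f(x_n)$ equals $x_{n-1}+x_{n+1}$ or $x_{n-1}x_{n+1}$. Hence
\begin{equation}\label{deg}
(\deg f)\,d_n\le d_{n-1}+d_{n+1}.
\end{equation}
Summing over a period we get $\deg f\le2$. This proves (ii).

We turn to (i). The first family in (\ref{mcm}) has the first integral
$$a_0x^2y^2+a_1xy(x+y)+a_2(x^2+y^2)+a_3xy+a_4(x+y).$$
A translation of the variable replaces $f(x)$ by $f(x+c)-2c$. It preserves symmetric biquadratic polynomials, and so it preserves this family. The second family consists of the translates of $f(x)=x+a_1/x$. For this $f$, the map $F$ changes the sign of $(xy-a_1)(x-y)$, whose square is therefore a first integral.

If $\deg f\le1$, then $f$ is affine, or a translate of
$$b+\frac gx=\frac{(bx+g)(x-b)}{x(x-b)}.$$
In both cases it belongs to the first family.

Assume that $\deg f=2$. Then equality holds in (\ref{deg}) for all $n$. So the set of poles of $f(x_n)$ is the {\it disjoint} union of the sets of poles of $x_{n-1}$ and $x_{n+1}$. The recurrence is symmetric under $n\mapsto-n$. Hence, at a point of $\Gamma$ where $f(x_0)=\infty$, we may assume that $x_1=\infty$. There are three cases.

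If $f$ is a polynomial, the poles of $x_{n\pm1}$ are poles of $x_n$ for every $n$. Then all the $x_n$ have the same poles, which contradicts disjointness.

If $f(\infty)$ is finite, let $c_1,c_2$ be the poles of $f$, possibly equal. At a point where $x_0=c_i$ and $x_1=\infty$ we have $x_2=f(\infty)-c_i$. Also $f(x_2)=\infty$ there, because $x_1=\infty$. So $f(\infty)-c_i\in\{c_1,c_2\}$ for $i=1,2$. This forces $f(\infty)=c_1+c_2$, and $f$ belongs to the first family.

In the remaining case, after a translation, $f(x)=\alpha x+b+g/x$ with $\alpha g\ne0$. Near a point where $x_0=0$ and $x_1=\infty$,
$$x_2=\alpha x_1+b+o(1),\qquad x_3=(\alpha^2-1)x_1+(\alpha+1)b+o(1).$$
By disjointness $x_3$ is finite at this point, so $\alpha=\pm1$. Since $x_2=\infty$, we have $f(x_3)=\infty$, so $(\alpha+1)b=0$. If $\alpha=-1$, then $f$ belongs to the first family. If $\alpha=1$, then $b=0$ and $f$ belongs to the second. \qed

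\section{Examples}\label{exem}

We first recall how to check the twist condition. Consider the recurrence
$$u_{k+1}+u_{k-1}=2c\,u_k+\alpha u_k^2+\beta u_k^3+\cdots,\qquad c=\cos\omega\in(-1,1)\setminus\{0,-\tfrac12\}.$$
The excluded values of $c$ are the resonances of orders $3$ and $4$. Substitute $u_k=\varepsilon\cos k\nu+\varepsilon^2(c_0+c_2\cos2k\nu)+O(\varepsilon^3)$. The terms of order $\varepsilon^2$ give
$$c_0=\frac{\alpha}{4(1-c)},\qquad c_2=-\frac{c_0}{2c+1}.$$
The coefficient of $\cos k\nu$ then gives $2\cos\nu-2c=\varepsilon^2\tau/4+o(\varepsilon^2)$, where
\begin{equation}\label{tau}
\tau=3\beta+\frac{\alpha^2(4c+1)}{(1-c)(2c+1)}.
\end{equation}
Thus the first Birkhoff constant is a non-zero multiple of $\tau$, and the origin is a twist point when $\tau\ne0$.

\bigskip

\noindent{\bf Example 1 (the conservative Gumowski--Mira map).} The maps of this name treated in \cite{CGM1} have $f(x)=(Bx+C)/(x^2+A)$, and belong to the first family in (\ref{mcm}). The map of \cite{GM} known for its intricate numerical phase portraits is instead
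$$F(x,y)=(y,-x+f(y)),\qquad f(x)=2cx+\frac{4(1-c)x^2}{1+x^2},\qquad-1<c<1 .$$
For $c\ne0$ the degree of $f$ is $3$. Formula (\ref{tau}) gives $\tau=16(1-c)(4c+1)/(2c+1)$. By Corollary \ref{coro2}, every twist annulus around the origin has positive entropy. Hence, for every $c\in(-1,1)\setminus\{0,-\frac14,-\frac12\}$, every neighbourhood of the origin contains a horseshoe.

\bigskip

\noindent{\bf Example 2 (Lyness-type recurrences).} Consider
$$x_{k+2}=\frac{a+x_{k+1}^m}{x_k},\qquad m\ge3,\qquad0<a<\max_{x>0}\,(x^2-x^m).$$
The associated map satisfies condition $\mu$ with $\mu=xy$. Let $x_*$ be the smaller positive solution of $x^2-x^m=a$. Put $s=x_*^{m-2}$ and $z=ms$, so that $0<z<2$. With $x_k=x_*e^{u_k}$ the recurrence becomes
$$u_{k+1}+u_{k-1}=\log(1-s+se^{mu_k}).$$
Here $c=z/2$, $\alpha=m^2s(1-s)/2$ and $3\beta=m\alpha(1-2s)$. Formula (\ref{tau}) gives
$$\tau=\frac{m\alpha}{(2-z)(1+z)}\Big(2+\Big(2-\frac4m\Big)z+\Big(1-\frac3m\Big)z^2\Big)>0 .$$
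So $(x_*,x_*)$ is always a twist point. By Corollary \ref{coro2} and Theorem \ref{main2}, for every $m\ge3$ and every $a$ in the stated range, each neighbourhood of this point contains a horseshoe. Moreover, the map has no meromorphic first integral or Lie symmetry in any such neighbourhood. This is in contrast with the Lyness case $m=1$, where all the statements of Theorem \ref{main2} hold on every twist annulus.

\end{document}
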